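# NULL RECURRENCE OF REINFORCED RANDOM WALKS ON WEDGES

Claude

*Autonomous unpublished manuscript*

We prove that the edge-reinforced random walk on a wedge of $\mathbb Z^3$ of logarithmic thickness has a phase transition inside its recurrent regime: it is positive recurrent for small initial weights and null recurrent for large ones. Logarithmic thickness is the borderline. On thinner wedges, the walk is positive recurrent for all initial weights. On wedges of at least logarithmic thickness, for large initial weights, it is null recurrent or transient according to the type of the simple random walk. The same holds for the vertex-reinforced jump process. The proofs use a random star–mesh transformation of the environment.

**1. Introduction.** A linearly reinforced random walk on a locally finite graph is a mixture of reversible Markov chains [11, 17]. These chains may be positive recurrent, null recurrent or transient. On trees, the environment has an independence structure, and the type can be studied directly [7]. On graphs with cycles, the first and the last of the three types are known to occur. Strong reinforcement gives positive recurrence on all graphs of bounded degree, as was shown by Sabot and Tarrès [17] and by Angel, Crawford and Kozma [2]. Weak reinforcement gives transience on $\mathbb Z^d$, $d\ge3$; see [4, 5, 17].

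Less is known about weak reinforcement on recurrent graphs. Merkl and Rolles proved exponential decay of the environment on a ladder [10] and polynomial decay on a diluted square lattice [12], by deforming the mixing measure. Sabot and Zeng [19] proved recurrence of the edge-reinforced random walk on $\mathbb Z^2$. Polynomial bounds for the vertex-reinforced jump process on $\mathbb Z^2$ are due to Sabot [16] and to Kozma and Peled [6]. Poudevigne [15] showed that both processes are recurrent whenever the simple random walk is. These results leave open whether a reinforced walk on a subgraph of $\mathbb Z^d$ can be null recurrent, and how large the subgraph must be before weak reinforcement stops localizing the walk.

In this article, we answer both questions with wedges of $\mathbb Z^3$. For a wedge of thickness $f(n)$ at distance $n$ from the origin, the simple random walk is recurrent exactly if $\sum_n1/(nf(n))$ diverges; this criterion goes back to T. Lyons [8]. For reinforced walks, we find a second threshold, at $f(n)\asymp\ln n$.

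The threshold agrees with the scaling theory of localization [1], which predicts that a film of conductance $g$ has a localization length exponential in $g$. A logarithmic threshold is also known for percolation on planar wedges [14].

1.1. *Results.* For $v\in\mathbb Z^3$, set $|v|:=\max\{|v_1|,|v_2|\}$. Let $f:\mathbb N_0\to\mathbb N$ be nondecreasing. The *wedge* $\mathbb W_f$ is the subgraph of $\mathbb Z^3$ induced by
$$\{v\in\mathbb Z^3:0\le v_3<f(|v|)\}.$$
We write $o$ for the origin and set
$$\rho(n):=\sum_{m=1}^n\frac1{mf(m)},\qquad \lambda_-:=\liminf_{n\to\infty}\frac{f(n)}{\ln n},\qquad\lambda_+:=\limsup_{n\to\infty}\frac{f(n)}{\ln n}.$$

Fix $a>0$. The *edge-reinforced random walk* crosses an adjacent edge with probability proportional to $a$ plus the number of earlier crossings of that edge. The *vertex-reinforced jump process* jumps to a neighbor $y$ at rate $a(1+\ell_y)$, where $\ell_y$ is the time spent at $y$ so far. By the *reinforced walk* we mean either the first process or the jump chain of the second, started at $o$. All results hold for both.

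The reinforced walk is *recurrent* if a.s. it visits every vertex infinitely often, and *transient* if a.s. it visits every vertex finitely often. A recurrent walk is *positive recurrent* if the asymptotic frequency of its visits to $o$ is a.s. positive, and *null recurrent* if this frequency is a.s. zero. Throughout, $c_1,c_2,\ldots$ are positive absolute constants.

THEOREM 1.1. *The reinforced walk on $\mathbb W_f$ has the following properties.*

(a) *If $a\lambda_+<c_1$, it is positive recurrent.*

(b) *If $a\min\{1,\lambda_-\}>c_2$ and $\rho(\infty)=\infty$, it is null recurrent.*

(c) *If $a\min\{1,\lambda_-\}>c_2$ and $\rho(\infty)<\infty$, it is transient.*

In particular, let $f(n)\sim\lambda\ln n$ with $0<\lambda\le1$. Then the walk is positive recurrent for $a<c_1/\lambda$ and null recurrent for $a>c_2/\lambda$. If $f(n)=o(\ln n)$, which includes slabs and $\mathbb Z^2$, there is no transition. We do not prove that the two phases on a logarithmic wedge are separated by a single critical value.

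The reinforced walk is a random walk among random conductances
$$c_{xy}=W_{xy}e^{u_x+u_y},\qquad u_o=0.\tag{1.1}$$
Here $W_{xy}=a$ for the jump process, whereas for the edge-reinforced walk the $W_{xy}$ are independent Gamma$(a,1)$ variables. We construct this environment in Section 2.4. Theorem 1.1 rests on the following bounds.

THEOREM 1.2. (a) *For all $a>0$ and all vertices $v$,*
$$E[e^{u_v/2}]\le\exp\Big(-\frac{\rho(|v|)}{64a+32}\Big).$$

(b) *If $a\min\{1,\lambda_-\}>c_2$, there is $C=C(a,f)<\infty$ such that for all $v$ with $v_3=0$,*
$$E[e^{-2u_v}]\le C\exp\Big(\frac{c_3\rho(|v|)}a\Big).$$

(c) *If $a\lambda_+<c_1$, then a.s. $u_v\le-|v|^{1/20}$ for all but finitely many $v$.*

Note that $E[e^{u_v/2}]\ge E[e^{-2u_v}]^{-1/4}$. Thus, in the null recurrent phase of a logarithmic wedge, $E[e^{u_v/2}]$ lies between two negative powers of $\ln|v|$ along the base plane.

1.2. *Overview of the proofs.* Removing a vertex from a finite graph turns the mixing measure into a mixing measure with new, random weights. This is a form of the restriction and conditioning properties found in [9, 18, 19]. We give a direct proof in Section 2, together with some consequences.

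Section 3 contains parts (a) and (b) of Theorem 1.2. Part (a) is a version of the deformation argument of Merkl and Rolles [10, 12], close to the one in [16]. For part (b), we combine a Ward identity with Thomson's principle, as Disertori, Spencer and Zirnbauer [5] do. We use the moment $E[e^{-2u_v}]$, for which the resulting inequality is linear and closed.

In Section 4, we show that the mean conductance of a square piece of a slab drops by a fixed amount when its side length is multiplied by $25$, until it is of order one. It then decays geometrically. Once it is small, a series estimate for annuli takes over. The general plan, first reducing a stiffness across scales and then passing to annuli, also appears in the proof [21] of exponential decay in planar $O(N)$ models; for that theorem, see also [3, 20].

Theorem 1.1 is deduced in Section 5.

**2. Reinforced walks on finite graphs.** A *network* is a finite set $V$ with symmetric weights $w_{xy}\ge0$, $w_{xx}=0$, whose positive entries form a connected graph. For disjoint $A,B\subset V$ and functions $\varphi,\psi$ on $V$, we write
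$$w(A,B):=\sum_{x\in A,\,y\in B}w_{xy},\qquad \mathcal E_w(\varphi,\psi):=\sum_{\{x,y\}}w_{xy}(\varphi_x-\varphi_y)(\psi_x-\psi_y),$$
and $\mathcal E_w(\varphi):=\mathcal E_w(\varphi,\varphi)$. For standard facts on electrical networks, we refer to [13].

2.1. *The random environment.* Fix a root $o\in V$. For $u\in\mathbb R^V$ with $u_o=0$, let
$$\mathcal D(w,u):=\sum_T\prod_{\{x,y\}\in T}w_{xy}e^{u_x+u_y},$$
where $T$ runs over the spanning trees. Define the density
$$\mu^w(u):=(2\pi)^{-(|V|-1)/2}\exp\Big[-\sum_{\{x,y\}}w_{xy}(\cosh(u_x-u_y)-1)-\sum_xu_x\Big]\sqrt{\mathcal D(w,u)}\tag{2.1}$$
with respect to $\prod_{x\ne o}du_x$.

THEOREM 2.1 ([17], Theorems 1 and 2). *The function $\mu^w$ is a probability density. The jump chain of the vertex-reinforced jump process with weights $w$, started at $o$, is the random walk among the conductances $w_{xy}e^{u_x+u_y}$, where $u$ has law $\mu^w$. If the edge weights are first drawn independently from the Gamma$(a,1)$ law, one obtains the edge-reinforced random walk with initial weights $a$.*

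2.2. *Removing vertices.* For $\eta>0$, let $\mathrm{IG}(\eta)$ be the inverse Gaussian law with density
$$\sqrt{\eta/(2\pi)}\;\zeta^{-3/2}\exp[-\eta(\zeta-1)^2/(2\zeta)],\qquad\zeta>0.$$
We use the following standard moments:
$$E\zeta=1,\quad E(\zeta-1)^2=\frac1\eta,\quad E(\zeta-1)^3=\frac3{\eta^2},\quad E\zeta^{-1}=1+\frac1\eta,\quad E\zeta^{-2}=1+\frac3\eta+\frac3{\eta^2}.\tag{2.2}$$

To *remove* a vertex $y$ means the following. Set $\eta:=\sum_xw_{xy}$, draw $\zeta$ from $\mathrm{IG}(\eta)$, and give $V\setminus\{y\}$ the weights
$$w'_{xz}:=w_{xz}+\zeta\,\frac{w_{xy}w_{yz}}\eta,\qquad x\neq z.\tag{2.3}$$

LEMMA 2.2. *Let $u$ have law $\mu^w$, and let $y\ne o$. Define $\zeta$ by*
$$e^{u_y}=\frac\zeta\eta\sum_xw_{xy}e^{u_x}.\tag{2.4}$$
*Then $\zeta$ has law $\mathrm{IG}(\eta)$. Given $\zeta$, the restriction $u'$ of $u$ to $V\setminus\{y\}$ has law $\mu^{w'}$. The conductances $w'_{xz}e^{u_x+u_z}$ are the star–mesh transform at $y$ of the conductances $c_{xz}=w_{xz}e^{u_x+u_z}$.*

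PROOF. Put $s:=\zeta/\eta$ and $c_y:=\sum_xc_{xy}=e^{2u_y}/s$. Then
$$\frac{c_{xy}c_{yz}}{c_y}=s\,w_{xy}w_{yz}e^{u_x+u_z},\tag{2.5}$$
which is the last claim. The matrix-tree theorem and the Schur complement formula now give $\mathcal D(w,u)=c_y\mathcal D(w',u')$. Hence
$$e^{-u_y}\sqrt{\mathcal D(w,u)}=s^{-1/2}\sqrt{\mathcal D(w',u')}.$$
Furthermore, by (2.4),
$$\sum_xw_{xy}(\cosh(u_x-u_y)-1)=\frac{(1-\eta s)^2}{2s}+\sum_{\{x,z\}}s\,w_{xy}w_{yz}(\cosh(u_x-u_z)-1).$$
For fixed $u'$, we have $du_y=ds/s$. Thus $(s,u')$ has the density
$$(2\pi)^{-1/2}s^{-3/2}e^{-(1-\eta s)^2/(2s)}\mu^{w'}(u').\qquad\square$$

For nonempty $S\subset V$, let $w^S$ be the random network left after removing the vertices of $V\setminus S$ one by one. Choose the root in $S$. By Lemma 2.2, the conductances $w^S_{xz}e^{u_x+u_z}$ form the electrical trace of $c$ on $S$, and given $w^S$, the field $u|_S$ has law $\mu^{w^S}$. Since the trace does not depend on the order of the removals, neither does the law of $w^S$. By (2.3), this law does not depend on the root either.

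Two further properties can be read off from (2.3). First, the weights between surviving vertices only increase. Second, removal is *local*: the connected components of $V\setminus S$ contribute independently to $w^S$, and each contribution uses only the weights of the edges meeting that component.

Take $S=\{o,x\}$ and write $\omega:=w^S_{ox}$. Given $\omega$, the variable $e^{u_x}$ has law $\mathrm{IG}(\omega)$. The effective resistance between $o$ and $x$ for the conductances $c$ is $R^c(o,x)=e^{-u_x}/\omega$. Therefore, (2.2) yields
$$E[e^{u_x}]=1,\qquad E[e^{-2u_x}]=1+3E[R^c(o,x)].\tag{2.6}$$

Next, we record the effect of one removal on energies. Let $\xi$ be a random neighbor of $y$, equal to $x$ with probability $w_{xy}/\eta$. Let $m(\varphi)$ be the mean of $\varphi_\xi-\varphi_y$, and let $\operatorname{cov}(\varphi,\psi)$ be the covariance of $\varphi_\xi$ and $\psi_\xi$. The deleted edges contribute $\eta[\operatorname{cov}(\varphi,\psi)+m(\varphi)m(\psi)]$ to $\mathcal E_w(\varphi,\psi)$. The new weights contribute $\zeta\eta\operatorname{cov}(\varphi,\psi)$. Hence
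$$\mathcal E_{w'}(\varphi,\psi)-\mathcal E_w(\varphi,\psi)=(\zeta-1)\eta\operatorname{cov}(\varphi,\psi)-\eta\,m(\varphi)m(\psi).\tag{2.7}$$
In particular, for every function $\varphi$ on $V$,
$$E[\mathcal E_{w^S}(\varphi)]\le\mathcal E_w(\varphi).\tag{2.8}$$
For a comparison of this kind between effective weights and effective conductances, see [15].

The next lemma says that a weakly attached set usually transmits much less than (2.8) allows.

LEMMA 2.3. *Let $t>0$.*

(a) *If $\eta_o:=\sum_xw_{ox}$ and $c_o:=\sum_xw_{ox}e^{u_x}$, then $P[c_o>t]\le3\eta_o/\sqrt t$.*

(b) *Let $A,B$ be disjoint and nonempty, with $w(A,B)=0$. For $S:=A\cup B$,*
$$P[w^S(A,B)>t]\le\frac{3w(S,V\setminus S)}{\sqrt t}.$$

PROOF. (a) Put $\theta:=\sqrt{1+2/t}$. Let $\tilde w$ be obtained by multiplying the weights at $o$ by $\theta$, and let $\tilde u_x:=u_x+\ln\theta$ for $x\ne o$. This multiplies every conductance by $\theta^2$, so that $e^{-\sum_xu_x}\sqrt{\mathcal D}$ is unchanged. Comparing the exponents in (2.1), we get
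$$e^{-c_o/t}\mu^w(u)=e^{-(\theta-1)\eta_o}\mu^{\tilde w}(\tilde u).$$
Consequently,
$$(1-e^{-1})P[c_o>t]\le1-E[e^{-c_o/t}]\le(\theta-1)\eta_o\le\eta_o\sqrt{2/t}.$$

(b) Identify all vertices of $S$ to a single root $o$, adding parallel weights. This does not change the parameter $\eta$ in any removal of a vertex outside $S$. Thus we can use the same variables $\zeta$ in both networks.

In terms of the current weights, removing $y$ increases $w(A,B)$ by $s\,w(A,\{y\})w(B,\{y\})\le s\,w_{oy}^2$. In the identified network, the total conductance at $o$ decreases by $c_{oy}^2/c_y=s\,w_{oy}^2$. This total starts at $c_o$ and ends at zero. Hence $w^S(A,B)\le c_o$, and (a) applies. $\square$

2.3. *Mean effective weights.* From now on, the initial weights are the variables $W$ from (1.1) on a finite connected subgraph of $\mathbb Z^3$. Expectations include the average over $W$. For disjoint nonempty sets $A$ and $B$, define
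$$K(A,B):=E[W^{A\cup B}(A,B)].$$

LEMMA 2.4. (a) *If $S\supset A\cup B$, and $\varphi$ equals $1$ on $A$ and $0$ on $B$, then $K(A,B)\le E[\mathcal E_{W^S}(\varphi)]$.*

(b) *$K$ is increasing in both arguments.*

(c) *If $A,A',B$ are disjoint, then $K(A\cup A',B)\le K(A,B)+K(A',B)$.*

PROOF. For (a), apply (2.8) to the network $W^S$. Taking $\varphi$ to be an indicator function gives (b). For (c), let $S=A\cup A'\cup B$. Since further removals increase the surviving weights, $E[W^S(A,B)]\le K(A,B)$. The same holds for $A'$. $\square$

2.4. *The environment on the wedge.* Let $G_n$ be the part of $\mathbb W_f$ with $|v|\le n$. On $G_n$, draw $W$, and then draw $u$ from $\mu^W$. The variables $u_x$ are tight from above, uniformly in $n$, by (2.6). They are tight from below because (2.4) gives $e^{u_y}\ge(\zeta/\eta)W_{xy}e^{u_x}$ along any path leaving $o$.

We fix a weak limit point of the laws of $(W,u)$ as $n\to\infty$. This is the environment in Theorem 1.2. The probability of a given finite path is a bounded continuous function of finitely many conductances. Moreover, the first $t$ steps of the reinforced walk have the same law on $G_n$ and on $\mathbb W_f$ if $n>t$. Hence the reinforced walk on $\mathbb W_f$ is the random walk among the limiting conductances (1.1); compare [11].

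Upper bounds for expectations of nonnegative continuous local functions pass to the limit, as do upper bounds for probabilities of open sets. We prove all such bounds on $G_n$ for large $n$.

**3. Bounds for the environment.** At most $8mf(m)$ edges join $\{|v|=m-1\}$ to $\{|v|=m\}$. By the Nash-Williams inequality, the effective resistance for unit conductances therefore satisfies
$$R(o,\{v:|v|\ge n\})\ge\rho(n)/8.\tag{3.1}$$

3.1. *A deformation of the mixing measure.*

PROOF OF THEOREM 1.2(a). Let $\varphi$ be a function with $\varphi_o=0$. For an edge $e=\{x,y\}$, put $\gamma_e:=\cosh(\varphi_x-\varphi_y)$ and $\tilde W_e:=W_e/\gamma_e$. Then $W_e\cosh(u_x-u_y)$ is the average of the corresponding expressions for $(\tilde W,u+\varphi)$ and $(\tilde W,u-\varphi)$. By the Cauchy–Schwarz inequality,
$$\mathcal D(W,u)\le\Big(\prod_e\gamma_e\Big)\sqrt{\mathcal D(\tilde W,u+\varphi)\,\mathcal D(\tilde W,u-\varphi)}.$$
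It follows that
$$\mu^W(u)\le\Big(\prod_ee^{W_e-\tilde W_e}\gamma_e^{1/2}\Big)\sqrt{\mu^{\tilde W}(u+\varphi)\,\mu^{\tilde W}(u-\varphi)}.$$
By (2.6), we have $\int e^{u_v}\mu^{\tilde W}(u+\varphi)\,du=e^{-\varphi_v}$. For both choices of the weights, $E[e^{W_e-\tilde W_e}]\le\gamma_e^a$. Another application of the Cauchy–Schwarz inequality gives
$$E[e^{u_v/2}]\le e^{-\varphi_v/2}\prod_e\gamma_e^{a+1/2}\le\exp\Big[-\frac{\varphi_v}2+\frac{2a+1}4\sum_{\{x,y\}}(\varphi_x-\varphi_y)^2\Big],$$
where the sum runs over the edges.

Choose $\varphi$ harmonic outside $\{o,v\}$, with $\varphi_v=R(o,v)/(2a+1)$. The exponent is then $-R(o,v)/(8a+4)$, and (3.1) completes the proof. $\square$

3.2. *Flows in the wedge.* In the next lemma, the energy of a flow $\theta$ is $\sum_e\theta_e^2$.

LEMMA 3.1. *Let $Q$ be a box in $\mathbb Z^3$ with horizontal side lengths in $[n,4n]$ and height $H\le n$.*

(a) *The uniform distributions on any two subsets of $Q$ with at least $n^2H/2$ points each are joined by a flow in $Q$ of energy at most $16/H$.*

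(b) *Any point of $Q$ is joined to the uniform distribution on $Q$ by a flow in $Q$ of energy at most $c_4(1+\ln(2n)/H)$.*

PROOF. The Laplacian of $Q$ has an orthonormal basis of eigenfunctions $\chi_k$ which are products of cosines. They satisfy $\chi_k^2\le8/(n^2H)$, and their eigenvalues satisfy
$$\Lambda_k\ge\frac{k_1^2+k_2^2}{4n^2}+\frac{4k_3^2}{H^2},\qquad0\le k_1,k_2<4n,\quad0\le k_3<H.$$
The least energy of a flow from $\nu$ to $\nu'$ is $\sum_{k\ne0}\langle\nu-\nu',\chi_k\rangle^2/\Lambda_k$.

In case (a), this is at most $4n^2\|\nu-\nu'\|_2^2\le16/H$. In case (b), it is at most $8(n^2H)^{-1}\sum_{k\ne0}\Lambda_k^{-1}$. The terms of the last sum with $k_3=0$ contribute $O(n^2\ln(2n))$. Those with a fixed $k_3\ge1$ contribute $O(n^2\ln(2H/k_3))$, and these bounds add up to $O(n^2H)$. $\square$

Assume for the rest of this section that $\lambda:=\min\{1,\lambda_-\}>0$. Define
$$H_0:=1,\qquad H_j:=\min\{2H_{j-1},f(2^j)\}.$$
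Then $H_{j-1}\le H_j\le2^j$. Summing the inequalities $1/H_j\le1/(2H_{j-1})+1/f(2^j)$ gives
$$\sum_{j=0}^k\frac1{H_j}\le2+4\rho(2^k).\tag{3.2}$$
We have $f(2^j)\ge\lambda j/2$ for large $j$. Hence there is $j_0\ge1$ such that $H_j\ge\lambda j/2$ for all $j\ge j_0$.

The disjoint boxes
$$Q_j:=[2^j,2^{j+1})\times[0,2^{j+1})\times[0,H_j)$$
lie in the wedge. Let $\nu_j$ be the uniform distribution on $Q_j$. We need two kinds of flows.

(F1) There is a flow $\theta^j$ from $\nu_{j-1}$ to $\nu_j$, supported in $Q_{j-1}\cup Q_j$, of energy at most $c_5/H_j$.

(F2) For $j\ge j_0$, every $v\in Q_j$ is joined to $\nu_j$ by a flow in $Q_j$ of energy at most $c_5/\lambda$.

The second statement is Lemma 3.1(b). For the first, let $Q':=[2^{j-1},2^{j+1})\times[0,2^j)\times[0,H_{j-1})$. Apply Lemma 3.1(a) in $Q'$ to move $\nu_{j-1}$ to the uniform distribution on $Q'\cap Q_j$, and then in $Q_j$ to move this distribution to $\nu_j$.

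3.3. *Bounding negative moments.* Write $N(v):=E[e^{-2u_v}]$.

PROPOSITION 3.2. *If $a\lambda>c_2$, there is $C=C(a,f)$ such that the following holds. For $k\ge j_0$, all vertices $v$ and edges $e$ in $Q_{j_0}\cup\dots\cup Q_k$ satisfy*
$$\max\{N(v),E[1/c_e]\}\le C\exp(c_3\rho(2^k)/a).$$

PROOF. We take $c_2\ge4$, so that $a>4$. We first condition on all weights being at least $\varepsilon$, where $0<\varepsilon<a$. Then (2.1) shows that every $N(v)$ is finite. The bounds below do not depend on $\varepsilon$ or on the size of the graph, so we can let $\varepsilon\downarrow0$ at the end by monotone convergence.

We claim that, for every edge $e=\{x,y\}$,
$$E[1/c_e]\le\frac{N(x)+N(y)}{2(a-1)}.\tag{3.3}$$
For constant weights, this is clear. For Gamma weights, the conditional density of $W_e$, given $u$ and the other weights, is $W_e^{a-1}e^{-W_e\cosh(u_x-u_y)}$ times a nondecreasing function of $W_e$. Hence
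$$E[1/W_e\mid u]\le\frac{\cosh(u_x-u_y)}{a-1}.$$
Multiplying by $e^{-u_x-u_y}$ and taking expectations gives (3.3).

By (2.6) and the triangle inequality for resistances,
$$N(v)\le N(v')+3E[R^c(v',v)].\tag{3.4}$$
For neighbors $v$ and $v'$, (3.3) and (3.4) imply $N(v)\le3N(v')$. Thus
$$N(v)\le3^{\operatorname{dist}(o,v)}.\tag{3.5}$$

Let $N_k$ be the maximum of $N$ on $Q_{j_0}\cup\dots\cup Q_k$. Fix $v'\in Q_{j_0}$, and let $v\in Q_k$ with $k>j_0$. The sum of $\theta^{j_0+1},\dots,\theta^k$ and two flows from (F2) is a unit flow from $v'$ to $v$. Each edge is used by at most three of the summands. Thomson's principle and (3.3) yield
$$E[R^c(v',v)]\le\frac{3c_5}{a-1}\Big(\frac{2N_k}\lambda+\sum_{j=j_0+1}^k\frac{N_j}{H_j}\Big).$$
The right-hand side increases with $k$. Inserting this bound into (3.4), we obtain
$$N_k\le N_{j_0}+\frac{c_6}{a\lambda}N_k+\frac{c_6}a\sum_{j_0<j<k}\frac{N_j}{H_j}.$$
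Set $c_2:=\max\{4,2c_6\}$. Then the second term is at most $N_k/2$, and the discrete Gronwall inequality gives
$$N_k\le2N_{j_0}\exp\Big(\frac{2c_6}a\sum_{j<k}\frac1{H_j}\Big).$$
The claim follows from (3.2), (3.3) and (3.5), with $c_3:=8c_6$. $\square$

PROOF OF THEOREM 1.2(b). By the symmetries of $G_n$, we may assume $0\le v_2\le v_1$. If $2^k\le|v|<2^{k+1}$ with $k\ge j_0$, then $v\in Q_k$, and Proposition 3.2 applies. The finitely many remaining vertices are covered by (3.5). $\square$

**4. The conductance of a slab.** In Sections 4.1–4.3, we work on the slab $\mathbb Z^2\times\{0,\dots,H-1\}$.

4.1. *Blocks.* Let $L=5^k$. The *block of level $k$* consists of all edges $\{v,v+e_i\}$ of the slab with $(v_1,v_2)\in[0,L)^2$ and $i\in\{1,2,3\}$, together with their endpoints. Its translates by $L\mathbb Z^2$ partition the edges of the slab. The *interior* of the block is the set of vertices with $(v_1,v_2)\in(0,L)^2$. Every edge meeting the interior belongs to the block.

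Remove the interior. Let $X_k$ be the energy of the function $v\mapsto v_1/L$ in the remaining network, and put
$$\sigma_k:=E[X_k],\qquad\delta_k:=\sigma_k-\sigma_{k+1}.$$
Then $\sigma_0=aH$. By symmetry, $v\mapsto v_2/L$ also has mean energy $\sigma_k$. Therefore, a function of $(v_1,v_2)/L$ with Lipschitz constant $\ell$ has mean energy at most $2\ell^2\sigma_k$.

A block of level $k+1$ is the union of $25$ blocks of level $k$. Remove their interiors first. By locality, this leaves the sum of $25$ independent networks. We regard it as the state at time $0$. Then remove the other interior vertices of the large block at times $t=1,\dots,n$.

Let $\mathcal F_t$ be the resulting filtration, and let $w^t$ and $\mathcal E_t$ be the weights and the energy at time $t$. We attach the index $t$ to the quantities in (2.7) for the $t$th removal. Thus $\eta_t$, $m_t$ and $\operatorname{cov}_t$ are $\mathcal F_{t-1}$-measurable. All weights have finite moments of every order, since the conditional moments of $\zeta_t\eta_t$ are polynomials in $\eta_t$.

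We use the coordinates $x=(v_1,v_2)/L\in[0,5]^2$ and the three functions
$$\varphi_1(x):=x_1,\qquad\varphi_2(x):=(x_1-\tfrac52)\big(1-d(x,[1,4]^2)\big)_+,\qquad\varphi_3(x):=\big(1-d(x,[2,3]^2)\big)_+.$$
Here $d$ is the distance in the maximum norm. Both $\varphi_2$ and $\varphi_3$ vanish on the boundary of $[0,5]^2$, and both are bounded in absolute value by $3/2$. The Lipschitz bound gives
$$E[\mathcal E_0(\varphi_2)],\quad E[\mathcal E_0(\varphi_3)],\quad E[\mathcal E_0(\varphi_1-\varphi_2)]\ \le\ c_7\sigma_k.\tag{4.1}$$
We realize $X_k$ as the contribution of the central block to $\mathcal E_0(\varphi_1)$, and $X_{k+1}$ as $\mathcal E_n(\varphi_1)/25$.

The first lemma shows that unusually large values of $X_k$ cause a loss of conductance at the next level.

LEMMA 4.1. *We have $E[(X_k-c_7\sigma_k)_+]\le25\delta_k$. In particular, $\delta_k\ge0$.*

PROOF. Let $F:=\{X_k>c_7\sigma_k\}$. The function $\varphi_1-\varphi_2$ has the same boundary values as $\varphi_1$. It is constant on the central block, so $\mathcal E_0(\varphi_1-\varphi_2)$ is independent of $F$. Apply (2.8) conditionally on $\mathcal F_0$, with the function $\varphi_1-\varphi_2$ on $F$ and with $\varphi_1$ on $F^c$. We get
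$$25\sigma_{k+1}\le E[\mathcal E_0(\varphi_1);F^c]+c_7\sigma_kP[F]\le25\sigma_k-E[X_k-c_7\sigma_k;F].\qquad\square$$

4.2. *Loss of conductance.* The following proposition is the main step toward positive recurrence.

PROPOSITION 4.2. *For all $a$, $H$ and $k$,*
$$\sigma_{k+2}\le\sigma_k-c_8\min\{1,\sigma_k\}.$$

We prove it by following the trilinear expression
$$T_t:=\sum_{\{x,z\}}w^t_{xz}\,(\varphi_1(x)-\varphi_1(z))(\varphi_2(x)-\varphi_2(z))(\varphi_3(x)+\varphi_3(z)).$$
At time $0$, an edge with an endpoint in $\{\varphi_3>0\}$ lies above $[1,4]^2$, where $\varphi_1-\varphi_2$ is constant. At time $n$, only boundary vertices are left. Hence
$$T_0\ge2X_k,\qquad T_n=0.\tag{4.2}$$

Abbreviate $m^i_t:=m_t(\varphi_i)$ and $C^{ij}_t:=\operatorname{cov}_t(\varphi_i,\varphi_j)$.

LEMMA 4.3. *There are $\mathcal F_{t-1}$-measurable variables $b_t\in[0,2]$ such that*
$$E[T_t-T_{t-1}\mid\mathcal F_{t-1}]=\eta_t\big(C^{12}_tm^3_t-C^{13}_tm^2_t-C^{23}_tm^1_t-b_tm^1_tm^2_t\big).\tag{4.3}$$

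PROOF. We drop the index $t$. Let $y$ be the removed vertex and $\xi$ its random neighbor. Let $g$ be the mean of $\varphi_3(\xi)$, and let $q$ be the mixed third central moment of $\varphi_1(\xi),\varphi_2(\xi),\varphi_3(\xi)$. Put $b:=g+\varphi_3(y)=2g-m^3$.

Expanding around the means, we see that the deleted edges contribute
$$\eta\big(q+bC^{12}+C^{13}m^2+C^{23}m^1+bm^1m^2\big)$$
to $T$. The contribution of the new weights is $\zeta\eta/2$ times an average over two independent copies of $\xi$. It equals $\zeta\eta(q+2gC^{12})$. Subtract, and use $E\zeta=1$. $\square$

To estimate the right-hand side of (4.3), define
$$A^{ij}_t:=\sum_{s\le t}\eta_sm^i_sm^j_s,\qquad A^i_t:=A^{ii}_t,\qquad Z^i_t:=\sum_{s\le t}(\zeta_s-1)\eta_sm^i_s,\qquad\alpha_i:=E[A^i_n].$$
By (2.2), $Z^i$ is a martingale with predictable quadratic variation $A^i$. By (2.7),
$$M^{ij}_t:=\mathcal E_t(\varphi_i,\varphi_j)+A^{ij}_t$$
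is a martingale with increments $(\zeta_t-1)\eta_tC^{ij}_t$. It follows that
$$\alpha_1=25\delta_k,\qquad\alpha_2,\alpha_3\le c_7\sigma_k,\qquad M^{ij}_n=A^{ij}_n\quad\text{for }j\in\{2,3\}.\tag{4.4}$$

Let $\Gamma:=600c_7^2$. Let $\tau$ be the first time $t\in\{0,\dots,n-1\}$ such that, for some $i$,
$$(Z^i_t)^2>\Gamma\alpha_i\qquad\text{or}\qquad A^i_{t+1}>\Gamma\alpha_i.$$
Put $\tau:=n$ if there is no such time. Since $A^i$ is predictable, $\tau$ is a stopping time. The inequalities of Doob and Markov give
$$P[\tau<n]\le6/\Gamma.\tag{4.5}$$

LEMMA 4.4. *For $i,l\in\{1,2,3\}$ and $j\in\{2,3\}$,*
$$\Big|E\sum_{t\le\tau}\eta_tC^{ij}_tm^l_t\Big|^2\le\alpha_i\alpha_l(4\Gamma\alpha_j+14).$$

PROOF. The sum is the predictable covariation of $M^{ij}$ with the martingale $Z^l$ stopped at $\tau$. By (4.4), its expectation is $E[A^{ij}_nZ^l_\tau]$. Since $(A^{ij}_n)^2\le A^i_nA^j_n$, it suffices to show
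$$E[(Z^l_\tau)^2A^j_n]\le\alpha_l(4\Gamma\alpha_j+14).\tag{4.6}$$

By the definition of $\tau$,
$$A^l_\tau\le\Gamma\alpha_l,\qquad(Z^l_\tau)^2\le2\Gamma\alpha_l+2\sum_{t\le\tau}(Z^l_t-Z^l_{t-1})^2.\tag{4.7}$$
We have $E[A^j_n\mid\mathcal F_t]=M^{jj}_t$. Thus the second and third moments in (2.2) give
$$E[(Z^l_t-Z^l_{t-1})^2A^j_n\mid\mathcal F_{t-1}]=\eta_t(m^l_t)^2\big(M^{jj}_{t-1}+3C^{jj}_t\big).$$
Here $3C^{jj}_t\le27/4<7$, and $\{t\le\tau\}\in\mathcal F_{t-1}$. Summing over $t$, we obtain
$$E\Big[\sum_{t\le\tau}(Z^l_t-Z^l_{t-1})^2A^j_n\Big]\le E[A^l_\tau A^j_n]+7\alpha_l\le\Gamma\alpha_l\alpha_j+7\alpha_l.$$
Together with (4.7), this proves (4.6). $\square$

PROOF OF PROPOSITION 4.2. Write $\sigma:=\sigma_k>0$ and $\delta:=\delta_k+\delta_{k+1}$. Sum (4.3) up to time $\tau$ and take expectations. Lemma 4.4 bounds the first three terms. The fourth is at most $2\sqrt{\alpha_1\alpha_2}$ in absolute value. Using (4.4), we get
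$$|E[T_\tau]-E[T_0]|\le c_9\big(\sigma\sqrt\delta+\sqrt{\sigma\delta}\big).\tag{4.8}$$

It remains to bound $T_\tau$, which vanishes outside $F:=\{\tau<n\}$. We have
$$|T_\tau|\le2\sqrt{\mathcal E_\tau(\varphi_1)\mathcal E_\tau(\varphi_2)},\qquad E[\mathcal E_\tau(\varphi_2)]\le c_7\sigma.$$
Optional stopping for $M^{11}$ gives
$$E[\mathcal E_\tau(\varphi_1);F]\le25E[X_{k+1};F]+25\delta_k.$$
By Lemma 4.1 at level $k+1$ and by (4.5),
$$E[X_{k+1};F]\le25\delta_{k+1}+6c_7\sigma/\Gamma.$$
The Cauchy–Schwarz inequality and the choice of $\Gamma$ now yield
$$E|T_\tau|\le10\sqrt{c_7\sigma}\,\sqrt{25\delta+6c_7\sigma/\Gamma}\le50\sqrt{c_7\sigma\delta}+\sigma.$$

By (4.2), $E[T_0]\ge2\sigma$. Combining these bounds with (4.8), we find
$$\sigma\le c_{10}\big(\sigma\sqrt\delta+\sqrt{\sigma\delta}\big).$$
Hence $\delta\ge(2c_{10})^{-2}\min\{1,\sigma\}$. $\square$

4.3. *Annuli.* For $L\in\mathbb N$, define
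$$\kappa(L):=K(\{|v|\le L\},\{|v|\ge2L\}).$$
By locality, this can be computed in any sufficiently large finite piece of the slab.

LEMMA 4.5. *For integers $r\ge L$,*
$$K(\{|v|\le r\},\{|v|\ge r+2L\})\le\frac{9r}L\kappa(L).$$
*The same bound holds in a wedge which coincides with the slab on $\{r-2L\le|v|\le r+2L\}$.*

PROOF. Let $B:=\{|v|\ge r+2L\}$. After the annulus has been removed, all weight between $\{|v|\le r\}$ and $B$ is attached to $\{|v|=r\}$. Further removals only increase it. Thus the left-hand side is at most $K(\{|v|=r\},B)$.

The projection of $\{|v|=r\}$ is a cycle of length $8r$. Cut it into at most $9r/L$ arcs with at most $L$ points each. Let $A$ be the set of vertices above one arc, and let $y\in A$. Then $A\subset\{|v-y|\le L\}$ and $B\subset\{|v-y|\ge2L\}$. Lemma 2.4(b) and locality give $K(A,B)\le\kappa(L)$. Now use Lemma 2.4(c). $\square$

LEMMA 4.6. *We have $\kappa(12L)\le c_{11}\kappa(L)^2$, where $c_{11}:=3\cdot1200^2$.*

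PROOF. Let $\Sigma_i:=\{|v|=12L+2iL\}$ for $0\le i\le6$. First remove the vertices strictly between consecutive sets $\Sigma_i$. Let $Y_i$ be the resulting total weight between $\Sigma_{i-1}$ and $\Sigma_i$. By Lemma 4.5, $E[Y_i]\le200\kappa(L)$.

Next remove $\Sigma_1$, $\Sigma_3$ and $\Sigma_5$. For $j=1,2,3$, let $Y'_j$ be the total weight between $\Sigma_{2j-2}$ and $\Sigma_{2j}$. These three variables are independent by locality. Lemma 2.3(b), applied conditionally on the first stage, gives
$$P[Y'_j>t]\le\frac{3E[Y_{2j-1}+Y_{2j}]}{\sqrt t}\le\frac{1200\kappa(L)}{\sqrt t}.$$

Finally, remove $\Sigma_2$ and $\Sigma_4$. Before this step, each $Y'_j$ is the energy of a function which equals $1$ on $\{|v|\le12L\}$ and $0$ on $\{|v|\ge24L\}$. Hence (2.8) yields
$$\kappa(12L)\le E\big[\min_jY'_j\big]\le\int_0^\infty\min\Big\{1,\frac{1200\kappa(L)}{\sqrt t}\Big\}^3dt=c_{11}\kappa(L)^2.\qquad\square$$

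PROPOSITION 4.7. *There is an integer $L_0\le e^{c_{12}(aH+1)}$ such that*
$$\kappa(12^mL_0)\le\exp(-2^m)\qquad\text{for all }m\in\mathbb N_0.$$

PROOF. Let $L=5^k$. The annulus $\{L\le|v|\le2L\}$ is covered by twelve blocks of level $k$. Apply Lemma 2.4(a), with $S$ the complement of their interiors, to the function $\min\{1,(2-|v|/L)_+\}$. This function is constant on each of the other blocks. We get $\kappa(5^k)\le24\sigma_k$.

Recall that $\sigma_0=aH$. By Proposition 4.2, $\sigma_k\le1$ after $O(aH+1)$ levels. After a bounded number of further levels, we reach a length $L_0=5^k$ with $c_{11}\kappa(L_0)\le e^{-1}$. The claim follows by iterating Lemma 4.6. $\square$

4.4. *Decay of the environment on thin wedges.*

PROOF OF THEOREM 1.2(c). Set $c_1:=1/(4c_{12})$. Let $n=|v|$ be large, so that $af(n)\le c_1\ln n$. On $[n/2,n]$, the nondecreasing function $f$ takes at most $f(n)$ values. Hence it is constant, equal to some $H\le f(n)$, on an interval $I\subset[n/2,n]$ containing at least $n/(2f(n))$ integers.

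For this $H$, Proposition 4.7 gives $L_0\le e^{c_{12}}n^{1/4}$. Choose $m$ such that $L:=12^mL_0$ lies in $(\sqrt n/12,\sqrt n]$. Choose an integer $r$ with $[r-2L,r+2L]\subset I$. Note that $2^m\ge(L/L_0)^{1/4}$. By Lemmas 2.4(b) and 4.5, we have for large $n$
$$K(\{o\},\{v\})\le9n\exp\big(-(L/L_0)^{1/4}\big)\le\exp(-2n^{1/20}).$$

Let $\omega:=W^{\{o,v\}}_{ov}$, so that $E[\omega]=K(\{o\},\{v\})$. Lemma 2.3(a), applied to the network on $\{o,v\}$, gives $P[e^{u_v}>t\mid\omega]\le3\sqrt{\omega/t}$. By Jensen's inequality,
$$P[u_v>-n^{1/20}]\le3\exp(-n^{1/20}/2).$$
There are $8nf(n)=O(n\ln n)$ vertices with $|v|=n$. The Borel–Cantelli lemma completes the proof. $\square$

**5. Recurrence and transience.** By Section 2.4 and the ergodic theorem for Markov chains, it suffices to determine the almost sure type of the chain with conductances (1.1). The following lemma is a special case of a result in [15]. We include the short proof.

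LEMMA 5.1. *If $\rho(\infty)=\infty$, the reinforced walk is recurrent for every $a>0$.*

PROOF. Let $B:=\{|v|\ge n\}$ and $S:=\{o\}\cup B$, in a large finite piece of the wedge. For the conductances $c$, the effective conductance between $o$ and $B$ equals $\sum_{v\in B}W^S_{ov}e^{u_v}$. By (2.6), applied conditionally on $W^S$, its expectation is $K(\{o\},B)$. By (2.8), the Dirichlet principle and (3.1), this is at most $8a/\rho(n)$.

The bound passes to the infinite wedge. Letting $n\to\infty$, we see that the effective conductance from $o$ to infinity vanishes a.s. $\square$

PROOF OF THEOREM 1.1. (a) The wedge has polynomial growth, and the weights $W$ have exponential tails. Thus a.s. $W_{xy}\le|x|$ for all but finitely many edges. By Theorem 1.2(c), $\sum_ec_e<\infty$ a.s. Hence the chain is a.s. positive recurrent.

(b) The chain is recurrent by Lemma 5.1. Since $\lambda_->0$, we have $\rho(n)=O(\ln\ln n)$. Let $\Pi_k$ be the set of the $2^k$ edges on the first coordinate axis between $(2^k,0,0)$ and $(2^{k+1},0,0)$. By Proposition 3.2, $\max_{e\in\Pi_k}E[1/c_e]$ grows at most like a power of $k$. The inequality between the harmonic and arithmetic means gives
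$$E\Big[\Big(\sum_{e\in\Pi_k}c_e\Big)^{-1}\Big]\le4^{-k}\sum_{e\in\Pi_k}E[1/c_e]\longrightarrow0\qquad\text{as }k\to\infty.$$
Therefore $\sum_ec_e=\infty$ a.s. A recurrent reversible chain with infinite total conductance is null recurrent.

(c) Fix $v'\in Q_{j_0}$. Add the flow from $v'$ to $\nu_{j_0}$ given by (F2) to the flows $\theta^j$, $j>j_0$. The sum $\theta$ is a unit flow from $v'$ to infinity. By (F1) and (3.2), $\sum_e\theta_e^2<\infty$. By Proposition 3.2, $E[1/c_e]$ is bounded on the support of $\theta$. Hence $\sum_e\theta_e^2/c_e<\infty$ a.s., and the chain is a.s. transient by the finite energy criterion [8]. $\square$
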